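\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\fX}{\mathfrak X}
\newcommand{\bR}{\mathbf R}
\newcommand{\End}{\underline{\operatorname{End}}}
\newcommand{\Hom}{\underline{\operatorname{Hom}}}
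\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dlog}{dlog}

\title[Poincar\'e sheaves on Lagrangian fibrations]{Lagrangian fibrations of hyper-K\"ahler manifolds: Poincar\'e sheaves and derived categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to\mathbb P^g$ be a Lagrangian fibration with a section on a projective hyper-K\"ahler manifold.
Nothing is assumed about the deformation type or the singular fibers.
We extend the Poincar\'e bundle to a maximal Cohen-Macaulay sheaf over the whole base.
This sheaf satisfies the theorem of the square and makes $D^b(X)$ a weakly crepant categorical resolution of a symplectic compactification of the dual fibration.
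For a principally polarized fibration we obtain an autoequivalence, and for each known deformation type we obtain an equivalence with Kim's dual orbifold.
The main step is a local freeness theorem for rigid reflexive sheaves, proved by studying maximal orders in wildly ramified Brauer classes.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Varieties are complex unless stated otherwise.

An abelian scheme and its dual are tied together by the Poincar\'e bundle, which is multiplicative in each variable and is the kernel of a derived equivalence \cite{mukai}.
Now let $X\to B$ be a fibration with a section, of which only the general fiber is an abelian variety.
Bai \cite{bai} singles out three properties that one would like to keep over all of $B$.
In terms of a compactification $Y\to B$ of the dual family, they read as follows.
\begin{enumerate}
\item (Group action) An open subset $G\subset X$ is a commutative group scheme over $B$, and it acts on $X$.
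\item (Duality) The Poincar\'e bundle extends to a kernel $\cP$ on $X\times_BY$ which relates the derived categories of $X$ and $Y$.
\item (Theorem of the square) The kernel $\cP$ turns the action of $G$ into tensor product with line bundles.
\end{enumerate}

The basic test case is a Lagrangian fibration of a compact hyper-K\"ahler manifold, for which the duality problem goes back to Sawon \cite{sawon}.
Here (1) is a theorem of Kim \cite{kimneron} and Sacc\`a \cite{sacca}.
Property (2) is the subject of \cite[Question 1]{bai2}, and it is the main requirement for a dualizable abelian fibration in the sense of Maulik, Shen, and Yin \cite{msy}.

So far, duality has been proved for fibrations built from curves or surfaces.
Arinkin \cite{arinkin} treated compactified Jacobians of integral planar curves, and Melo, Rapagnetta, and Viviani \cite{mrv} those of reduced ones.
Twisted versions for manifolds of K3$^{[n]}$-type appear in \cite{adm,hs}.
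Yu \cite{yu} and Larsen \cite{larsen} treated compactified Prym varieties, which include the Laza-Sacc\`a-Voisin fibration.
Following an idea of Groechenig \cite{groechenig}, Bai \cite{bai} handled Hilbert schemes of elliptic surfaces, whose fibers can be non-reduced, and then deformed his kernel to the general Beauville-Mukai system \cite{bai2}.
Without a modular description, one has the partial transform of Arinkin and Fedorov \cite{af}, which requires integral fibers and does not compactify the dual.

We prove (2) and (3) with no assumption on the deformation type or the fibers.
Throughout, $X$ is a projective hyper-K\"ahler manifold of dimension $2g\ge4$, and
\[\pi:X\to B=\mathbb P^g\]
is a Lagrangian fibration with a section $\sigma$ and generic fiber $A$.

The dual family has a compactification $Y\to B$ which is a terminal symplectic variety (Definition \ref{dualmodel}).
It is singular in general, so one cannot ask for an equivalence with $D^b(Y)$.
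The following holds instead.

\begin{theorem}\label{main}
The Poincar\'e bundle extends to a maximal Cohen-Macaulay sheaf $\cP$ on $X\times_BY$, flat over $X$.
The functor
\[\Phi_{\cP}:\Perf(Y)\to D^b(X)\]
is fully faithful, and the functor $D^b(X)\to D^b(Y)$ with kernel $\cP^\vee\otimes\omega_{X/B}[g]$ is both left and right adjoint to it.
In other words, $D^b(X)$ is a weakly crepant categorical resolution of $Y$ in the sense of \cite{kuznetsov}.
\end{theorem}

When the dual can be written as a smooth quotient stack of $X$, we get an equivalence.

\begin{theorem}\label{equivalence}
Suppose that the kernel $K$ of some polarization of $A$ consists of translations which extend to automorphisms of $X$.
Then the Poincar\'e bundle extends to a maximal Cohen-Macaulay sheaf $\cP$ on $X\times_B[X/K]$ inducing an equivalence
\[D^b([X/K])\cong D^b(X).\]
\end{theorem}

With $K$ trivial, this is autoduality for every principally polarized $\pi$.
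By a theorem of Kim \cite[Theorem 1.1]{kimdual}, the hypothesis also holds whenever $X$ is of K3$^{[n]}$, generalized Kummer, OG6, or OG10-type.
In the Kummer and OG6 cases the dual $X/K$ has no symplectic resolution.

The third property holds in both settings.
Write $\cY$ for $Y$ or $[X/K]$, and $\mu:G\times_BX\to X$ for the action.

\begin{theorem}[Theorem of the square]\label{square}
The sheaf $\cP$ is invertible on $G\times_B\cY$, and on $G\times_BX\times_B\cY$ we have
\[(\mu\times\id)^\ast\cP\cong\pr_{13}^\ast\cP\otimes\pr_{23}^\ast\cP.\]
\end{theorem}

This is shown in Section \ref{s:square}, along with its consequence for Tate-Shafarevich twists.
Our kernel depends on a choice along the reducible fibers, and in the autodual case we do not claim that it is invariant under exchanging the factors, as the kernel of \cite{bai} is.

Here is the plan of the proof.
In Section \ref{s:codim1} we construct $\cP$ away from codimension two in $B$, by the method of Bridgeland and Maciocia \cite{bm}.
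As in \cite{arinkin}, a Cohen-Macaulay extension can only be the direct image of this sheaf.
To control the direct image, one has to know that certain reflexive sheaves on $X$, obtained as Fourier-Mukai transforms, are locally free.
In Section \ref{s:rigid} we find such sheaves $V$ of rank $p^g$ for large primes $p$.
Over a general line in $B$, the algebra $\End(V)$ has the same Hilbert polynomial, up to lower order terms, as the Frobenius direct image of the structure sheaf in characteristic $p$.

We turn this coincidence into a degeneration.
We twist $V$ by a Brauer class which is locally trivial over $B$ but wildly ramified at $p$.
The twisted endomorphism algebra has a unique maximal order on a $p$-adic model of $X$, and we prove that its special fiber is $\cO^{1/p}$.
This is done in Sections \ref{s:orders} and \ref{s:free}.
It gives local freeness together with a vanishing theorem, from which Theorems \ref{main} and \ref{equivalence} are deduced in Section \ref{s:poincare}.

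The idea of producing vector bundles from an Azumaya deformation of $\cO^{1/p}$ is due to Bezrukavnikov and Kaledin \cite{bezkal,kaledin}.
Their quantizations need the symplectic form to be locally exact in characteristic $p$, which fails on a compact $X$ at ordinary primes.
We replace them by orders in the wild Brauer classes of Bright and Newton \cite{bn} and Ambrosi, Newton, and Pagano \cite{anp}.
On manifolds of K3$^{[n]}$-type, bundles with the same invariants as ours were found by O'Grady, see \cite{ogrady}.

\section{The dual fibration in codimension one}\label{s:codim1}
We abbreviate maximal Cohen-Macaulay to MCM.
By $B^\circ\subset B$ we denote an open set whose complement has codimension at least two.
It will be shrunk finitely many times, and a superscript $\circ$ means restriction to it.
All our relative dualizing sheaves come from $B$, and until Section \ref{s:square} we suppress twists by line bundles from $B$.

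Let $\omega$ be the symplectic form, $q$ the Beauville-Bogomolov form, and $f$ the class of $\pi^\ast\cO(1)$.
Fix an ample line bundle $L$ on $X$.
We use the following facts \cite{mat1,mat2,mat3}.
The map $\pi$ is flat, $\omega$ vanishes on a resolution of any component of any fiber, and $R^i\pi_\ast\cO_X\cong\Omega^i_B$.
The kernel of restriction from $H^2(X,\mathbb Q)$ to a smooth fiber is $f^\perp$, so the monodromy invariants in $H^2$ of such a fiber form a line.
The Fujiki relation gives nonzero rational constants $C_0,C_1$ with
\begin{equation}\label{fujiki}
a^gf^g=C_0\,q(a,f)^g,\qquad a^gwf^{g-1}=C_1\,q(a,w)\,q(a,f)^{g-1}\quad(w\in f^\perp).
\end{equation}

Local $1$-forms on $B$ give commuting vertical vector fields on $X$, which we call Hamiltonian.
For a general line $\ell\subset B$, the preimage $X_\ell$ is smooth.
Equivalently, the Hamiltonian fields of the conormal directions of $\ell$ are pointwise independent along $X_\ell$.
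So we may assume that each fiber over $B^\circ$ carries $g-1$ pointwise independent Hamiltonian fields.

Let $K$ be a finite group of automorphisms of $X/B$ acting on $A$ by translations.
It acts trivially on $R^1\pi_\ast\cO_X$, hence on $H^2(X,\cO_X)$ and on $\omega$.
In particular its fixed loci have codimension at least two.

\begin{proposition}\label{codim1}
There is a smooth variety $Y_K^\circ$, projective and flat over $B^\circ$, with trivial canonical bundle and generic fiber $\Pic^0(A/K)$.
The Poincar\'e bundle extends to an MCM sheaf on $[X^\circ/K]\times_{B^\circ}Y_K^\circ$ which is trivial along $\sigma$ and induces a derived equivalence.
\end{proposition}
\begin{proof}
\emph{Step 1: stability.}
We break ties using the section, as Esteves \cite{esteves} does for curves.
Take degrees with respect to an ample class $H$ pulled back from $X/K$.
Let $b$ be a general point of a component of the discriminant, and view $X_b=\sum m_jC_j$ as a divisor on $X_\ell$.
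Let $J$ be the set of components meeting a $K$-translate of $\sigma$. They have multiplicity one.
By Zariski's lemma there is a $\mathbb Q$-divisor $D_b$ supported on $X_b$ with
\[D_b\cdot C_j\cdot H^{g-1}=1_J(j)-|J|\,\frac{\deg C_j}{\deg X_b}.\]
It is unique if we require it to be disjoint from $\sigma$, and it is invariant under $K$ and under monodromy.
So the $D_b$ are cut out by a $K$-invariant vertical $\mathbb Q$-divisor $D$ on $X$.

For a pure $g$-dimensional $K$-equivariant sheaf $F$ on a fiber, add
$\varepsilon\,D\cdot[F]\cdot H^{g-1}/\deg F$ to the usual slope, with $\varepsilon>0$ small and rational.
This amounts to tensoring $F$ with a fixed equivariant vector bundle before taking its Hilbert polynomial.
Semistable sheaves therefore have a moduli space projective over $B$, since they are the semistable modules over a coherent algebra on $X/K$ (\cite[Theorem 4.7]{simpson}, see also \cite{nironi}).
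Let $Y_K^\circ$ be the closure of $\Pic^0(A/K)$ in it, over $B^\circ$.

A sheaf $F$ in this closure has cycle $[X_b]$.
The cycle of a proper nonzero saturated equivariant subsheaf $F'$ contains either all of $J$ or none of it.
In both cases $D\cdot[F']\cdot H^{g-1}\ne0$, while $D\cdot[F]\cdot H^{g-1}=0$.
The unperturbed slopes lie in a discrete set, so $F'$ and $F$ have different slopes.
Thus $F$ is stable.

\emph{Step 2: the sheaves are Cohen-Macaulay.}
Let $G_b\subset\operatorname{Aut}(X_b)$ be the smallest algebraic subgroup whose Lie algebra contains the Hamiltonian fields.
It is connected and commutative, it commutes with $K$, and its orbits have dimension at least $g-1$.
A Hamiltonian field induces a vector field on the moduli space.
This vanishes along $\Pic^0(A/K)$, hence along its closure.
So $G_b$ fixes every $F\in Y^\circ_{K,b}$.
The locus where the pure sheaf $F$ is not Cohen-Macaulay is $G_b$-invariant and has dimension at most $g-2$, so it is empty.
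In particular $F$ is invertible at $\sigma(b)$, and rigidifying along $\sigma$ gives a universal sheaf.

\emph{Step 3: orthogonality.}
Let $Z_b\subset Y^\circ_{K,b}\times Y^\circ_{K,b}$ be the set of pairs $(F,F')$ with $\Ext^\ast_X(F,F')^K\neq0$.
We show that $\dim Z_b\le g+1$, using theta groups as in \cite{arinkin}.
The isomorphisms between $F$ and its translates form a $\mathbb G_m$-extension $\Theta_F$ of $G_b$, which has a class in $\Pic(G_b)$.
If $(F,F')\in Z_b$, then some $\Ext^i_{X_b}(F,F')^K$ is a nonzero representation of $\Theta_{F'}-\Theta_F$ of weight one.
Its determinant shows that $\Theta_{F'}-\Theta_F$ is torsion.

Any $\eta\in H^1(X_b,\cO)\cong\mathbb C^g$ extends to the nearby fibers, so tensoring with $\exp(\eta)$ preserves $Y^\circ_{K,b}$.
Let $O\subset X_b$ be a closed orbit. It is an abelian variety of dimension at least $g-1$.
Tensoring $F'$ with $\exp(\eta)$ adds to $\Theta_{F'}$ the pullback of $\exp(\eta)|_O$.
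The map $H^1(X_b,\cO)\to H^1(O,\cO)$ is onto, as one sees by contracting $\operatorname{Lie}G_b$ with $H$.
Only countably many elements of $\Pic^0(O)$ become torsion on $G_b$.
So for fixed $F,F'$, the set of $\eta$ with $(F,F'\otimes\exp(\eta))\in Z_b$ has dimension at most one.
Counting the triples $(\eta,F,F')$ in two ways gives $g+\dim Z_b\le2g+1$.

\emph{Step 4: the equivalence.}
Distinct points over the smooth locus are orthogonal.
Hence the pairs of points of $Y_K^\circ$ with a nonzero $\Ext$ group form a set of dimension $2g$.
We now apply the criterion of \cite[Theorem 6.1]{bm}, in the equivariant quasi-projective form proved in \cite[\S\S6--7]{bkr}.
It concerns an $n$-dimensional component of a fine moduli space of stable sheaves on a smooth $n$-dimensional space with trivial canonical bundle.
If the non-orthogonal pairs form a set of dimension at most $n+1$, then the component is smooth and the universal sheaf induces an equivalence.

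Comparing relative Serre functors shows that $Y_K^\circ$ has trivial canonical bundle.
The universal sheaf is flat over $Y_K^\circ$ with Cohen-Macaulay fibers, so it is MCM.
\end{proof}

\begin{lemma}\label{noflop}
If $K$ is the kernel of a polarization, then the isomorphism $\Pic^0(A/K)\cong A$ extends to $Y_K^\circ\cong X^\circ$.
\end{lemma}
\begin{proof}
These are birational relative minimal models, so they are isomorphic in codimension one.
Hamiltonian fields therefore extend to $Y_K^\circ$, and they preserve the locus $Z\subset X^\circ$ where the map is not an isomorphism.
After shrinking $B^\circ$, the fibers of $Z$ have dimension at most $g-1$.
So they are finite unions of closed $G_b$-orbits, and contain no rational curves.
A point of indeterminacy on the smooth variety $Y_K^\circ$ would produce such a curve.
Hence $Y_K^\circ\to X^\circ$ is a small birational morphism onto a smooth variety, and is an isomorphism.
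\end{proof}

For $K=1$, pull back $\omega$ by an isogeny $\Pic^0(A)\to A$.
The result is regular on every smooth projective model.
It is symplectic on $Y_1^\circ$, because the canonical bundle is trivial and regular functions are constant.
Under these conditions, \cite[Theorem 1]{sacca} extends $Y_1^\circ\to B^\circ$ to a projective Lagrangian fibration $Y\to B$ on a $\mathbb Q$-factorial terminal symplectic variety.
The variety $Y$ is Gorenstein and the fibers are equidimensional \cite{schwald}, so $Y$ is flat over $B$.

\begin{definition}\label{dualmodel}
A dual model $\cY$ is either any such compactification $Y$ (we then put $K=1$), or the stack $[X/K]$ in Theorem \ref{equivalence}.
\end{definition}

In both cases we have an MCM sheaf $\cP^\circ$ on $X^\circ\times_{B^\circ}\cY^\circ$ inducing an equivalence $D^b(\cY^\circ)\to D^b(X^\circ)$.
Let $\tau:B^\circ\to\cY^\circ$ be the zero section.
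The restrictions of $\cP^\circ$ along $\sigma$ and $\tau$ are MCM of rank one on smooth spaces, hence invertible, and one of them is trivial.
We twist by the inverse of the other.
Then, for each character $\rho$ of $K$, there is a section $\sigma_\rho$ of $\pi$ with
\begin{equation}\label{normalization}
\cP^\circ|_{X^\circ\times\tau}\cong\cO,\qquad \cP^\circ|_{\sigma_\rho\times\cY^\circ}\cong\cO\otimes\rho.
\end{equation}
Indeed, tensoring with $\rho$ preserves stability.
It acts on $Y_K^\circ\cong X^\circ$ as translation by an element of $\ker(\Pic^0(A/K)\to\Pic^0(A))=K$.

\section{Rigid bundles}\label{s:rigid}
For a complex $V$ of nonzero rank on $X^\circ$, write $\lambda(V)=c_1(V)/\rk V\in\NS(X)_{\mathbb Q}$.
Between such classes, $\equiv$ denotes equality modulo $\mathbb Qf$.
From now on, $\ell\subset B^\circ$ is a general line.

\begin{definition}
A vector bundle $V$ on $X^\circ$ is rigid if its traceless endomorphisms satisfy $\bR\pi_\ast\End_0(V)=0$.
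For a prime $p$, a $p$-bundle is a rigid bundle $V$ of rank $p^g$ such that $\nu(V):=p\,q(\lambda(V),f)$ is a $p$-adic unit and
\begin{equation}\label{c2}
\int_{X_\ell}\ch_2(\End V)\,L^{g-1}=\frac{p^{2g-2}-p^{2g}}{12}\int_{X_\ell}c_2(X)\,L^{g-1}.
\end{equation}
\end{definition}

The dual of a $p$-bundle is a $p$-bundle, and $\nu(V^\vee)=-\nu(V)$.
We also write $V$ for the reflexive extension to $X$.

\begin{lemma}\label{bott}
Consider the subring of $H^\ast(X_\ell,\mathbb Q)$ generated by the Chern classes of $X_\ell$, by $\NS(X)\cap f^\perp$, and by the components of $\ch(V)e^{-\lambda(V)}$ for rigid $V$.
It vanishes in degrees greater than $4$.
\end{lemma}
\begin{proof}
This is Bott's vanishing argument \cite{bott}.
Hamiltonian fields define a foliation $\mathcal F\cong\pi^\ast N_{\ell/B}^\vee$ on $X_\ell$ whose conormal bundle has rank two.
It suffices to check that the relevant Atiyah classes vanish along $\mathcal F$, for they then take values in this conormal bundle.
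For the traceless Atiyah class of $V$, this holds because $\End_0(V)\otimes\mathcal F^\vee$ is acyclic.
It holds for $\mathcal F$, which comes from $\ell$, and for $T_{X_\ell}/\mathcal F$, which has the Bott connection.
Finally, $H^1(X_\ell,\mathcal F^\vee)=H^0(\ell,R^1\pi_\ast\cO\otimes N_{\ell/B})$, so the class of a line bundle along $\mathcal F$ is detected on the smooth fibers.
\end{proof}

Let $\cY$ be $X$ or a dual model.
By a \emph{kernel} we mean an MCM sheaf $\cQ$ on $\cY^\circ\times_{B^\circ}X^\circ$ such that $\Phi_{\cQ}:D^b(\cY^\circ)\to D^b(X^\circ)$ is an equivalence.
It is flat over both factors.
The dual $\cQ^\vee$ is again a kernel, and its transpose induces $\Phi_{\cQ}^{-1}[-g]$.

\begin{proposition}\label{family}
Let $\cQ$ be a kernel and $M$ a relatively ample line bundle on the coarse space of $\cY^\circ$.
\begin{enumerate}
\item For $N\in D^b(\cY^\circ)$ of nonzero rank, the limit
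\[\theta=\theta(\cQ,M)=\lim_{|k|\to\infty}\lambda(\Phi_{\cQ}(N\otimes M^k))\]
exists modulo $\mathbb Qf$ and does not depend on $N$. Moreover $\theta(\cQ^\vee,M)\equiv-\theta$.
\item Suppose that $N$ is a shifted vector bundle and that $\Phi_{\cQ}(N)$ is a line bundle, of class $\lambda_0$.
Then $V_k=\Phi_{\cQ}(N\otimes M^k)$ has rank $n_k^g$, where $n_k=1+ck$ for some $c\in\mathbb Q^\times$, and
\[\lambda(V_k)\equiv\theta+\frac{\lambda_0-\theta}{n_k},\qquad q(\lambda_0-\theta,f)\ne0.\]
If $|n_k|$ is a sufficiently large prime $p$, then $V_k$ is a shift of a $p$-bundle.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) A class modulo $\mathbb Qf$ is determined by its pairings with all $w\in\NS(X)\cap f^\perp$, and by \eqref{fujiki} these can be computed on $X_\ell$.
On $\cY_\ell$, the numerical class of $N\otimes M^k$ is a polynomial in $k$.
A general complete intersection curve avoids the stacky locus.
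So the coefficient of $k^{g+1}$ is a multiple of a general point, and modulo this class the coefficient of $k^g$ is $\rk N$ times a fixed class.
The transform of a point has rank zero, and its $c_1$ is a multiple of $f$.
Hence $\rk$ and $q(c_1,w)$ of $\Phi_{\cQ}(N\otimes M^k)$ have degrees $g$ and at most $g$, and the ratio of their $k^g$-coefficients is independent of $N$.
The last claim is Serre duality.

(2) Over a smooth fiber, $N$ and the restrictions of $\cQ$ to points of $X_b$ are semi-homogeneous \cite{mukaish}, since equivalences take them to a line bundle and to points.
Their slopes are monodromy invariant, hence multiples of $M$.
So $\rk V_k$ is a constant times the $g$-th power of a nonconstant linear function, and it equals $1$ at $k=0$.

For $|k|\gg0$, the object $V_k$ is a shifted vector bundle.
It is rigid because $\bR\pi_\ast\End(V_k)\cong\bR\pi_\ast\End(V_0)=\bR\pi_\ast\cO$.
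As $\ch(V_k)$ is polynomial in $k$, Lemma \ref{bott} gives an identity of rational functions of $k$,
\[\ch(V_k)|_{X_\ell}=n_k^g\,e^{\lambda_k}(1+d_k),\qquad\lambda_k=\lambda(V_k).\]
Here $d_k$ lies in the degree $4$ part of the subring of that lemma, and $d_0=0$.

Put $s_k=q(\lambda_k,f)$.
On a smooth fiber, $\chi(V_k,V_l)=\chi(N,N\otimes M^{l-k})$ is a nonzero multiple of $(l-k)^g$.
Therefore
\begin{equation}\label{moebius}
s_l-s_k=c'\,\frac{l-k}{n_kn_l}\qquad\text{for some }c'\ne0.
\end{equation}
In particular $s_k$ has a simple pole where $n_k=0$.
For $w\in\NS(X)\cap f^\perp$, Lemma \ref{bott} and \eqref{fujiki} show that the polynomial $\int_{X_\ell}\ch(V_k)\,w$ is a nonzero constant times $n_k^gs_k^{g-1}q(\lambda_k,w)$.
So $q(\lambda_k,w)$ has at most a simple pole where $n_k=0$.
It has no other pole and tends to $q(\theta,w)$ at infinity.
This proves the formula for $\lambda_k$, and \eqref{moebius} gives $q(\lambda_0-\theta,f)\ne0$.
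It follows that $\nu(V_k)$ is a unit when $|n_k|=p$ is large.

It remains to prove \eqref{c2}.
On $X_\ell$, the number
\[\chi(V_k,V_l)=n_k^gn_l^g\int_{X_\ell}e^{\lambda_l-\lambda_k}(1+d_k)(1+d_l)\td(X_\ell)\]
depends only on $l-k$.
Expand it around $l=k$.
By Lemma \ref{bott} and \eqref{moebius}, the coefficient of $(l-k)^{g-1}$ is a nonzero constant times
\[n_k^2\int_{X_\ell}(2d_k+\td_2(X_\ell))\,L^{g-1}.\]
This expression is therefore equal to its value at $k=0$.
Since $\td_2(X_\ell)=c_2(X)/12$ and $\ch_2(\End V_k)=2n_k^{2g}d_k$, we obtain \eqref{c2}.
\end{proof}

Next we show that a $p$-bundle can be twisted by any $p$-torsion Brauer class without changing it locally over $B$.
Here and in the next two sections, $p$ is larger than a bound depending only on $\pi$ and $L$.

\begin{lemma}\label{stabilizer}
Let $V$ be a $p$-bundle, $U\subset B$ a contractible Stein open set, and $\eta\in H^1(X_U,\mathbb Z)$.
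Let $P_\eta$ be the flat line bundle with monodromy $\exp(2\pi i\eta/p)$.
Then $V\otimes P_\eta\cong V$ on $X_U$.
\end{lemma}
\begin{proof}
Contracting Hamiltonian fields with $\lambda=\lambda(V)$ gives a nonzero map $\Omega_B^1\to R^1\pi_\ast\cO\cong\Omega_B^1$.
It is an isomorphism because $\Omega_B^1$ is simple.
On a smooth fiber, $p\lambda$ is a $p$-adic unit times $L$.
So for some integer $e$ prime to $p$, the map $e(p\lambda)^{-1}$ takes $H^1(X_b,\mathbb Z)$ into $H_1(X_b,\mathbb Z)$.
Let $\xi$ be the Hamiltonian field on $X_U$ whose contraction with $\lambda$ is the image of $e\eta/p$.
Its flow $\varphi_s$ satisfies $\varphi_1=\id$.

By rigidity, $\xi$ lifts uniquely to $\mathbb P(V)$ over $U\cap B^\circ$.
So there $\varphi_s^\ast V$ is $V$ tensored with a line bundle depending holomorphically on $s$.
Comparing determinants identifies this line bundle, locally on the base, with $\exp(2\pi i\,se\eta/p)$.
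At $s=1$ we get $V\cong V\otimes P_\eta^{e}$, hence $V\cong V\otimes P_\eta$, locally on $U\cap B^\circ$.
The sheaf $\pi_\ast\Hom(V,V\otimes P_\eta)$ is thus reflexive of rank one on $U$.
It is therefore trivial, and a generator is an isomorphism.
\end{proof}

\begin{lemma}\label{twist}
Every $\beta\in\Br(X)[p]$ is represented by a gerbe, trivialized over the members of an analytic cover $\{U_i\}$ of $B$, with the following property.
For each $p$-bundle $V$ there is a twisted sheaf $V_\beta$ which becomes $V$ over each $U_i$.
The algebra $\End(V_\beta)$ satisfies \eqref{c2}.
\end{lemma}
\begin{proof}
The form $\omega$ vanishes on resolutions of the fibers.
By the theory of weights, the rational transcendental cohomology then restricts to zero on every fiber.
So $\NS(X)$ and the classes vanishing on all fibers generate a subgroup of finite index in $H^2(X,\mathbb Z)$.
As $p$ is large, $\beta$ therefore comes from a cocycle $\eta_{ij}$ with values in $R^1\pi_\ast\mathbb Z$, on a cover with contractible Stein intersections.
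The gerbe is given by the line bundles $P_{\eta_{ij}}$, rigidified along $\sigma$.

The isomorphisms $V\cong V\otimes P_{\eta_{ij}}$ satisfy the cocycle condition up to units on the base.
They can be corrected because $H^2(B,\cO^\times)=0$.
This defines $V_\beta$, which is algebraic by GAGA.

The algebra $\End(V_\beta)$ is obtained by regluing $\End(V)$ with automorphisms of order dividing $p$.
For $m\gg0$, this changes $\det\pi_\ast(\End(V)\otimes L^m)|_\ell$ by a cocycle of roots of unity.
So the Hilbert polynomial on $X_\ell$ is unchanged.
\end{proof}

\section{Orders in a wild Brauer class}\label{s:orders}
Spread out $\pi$, $\omega$, and generators of $\NS(X)$ over a finitely generated ring.
For every large $p$, Hensel's lemma embeds this ring in the integers of a finite unramified extension of $\mathbb Q_p$.
Extend the embedding to an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$.
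We get a smooth projective model $\fX\to\mathbb P^g_{\cO_E}$ over the integers of a $p$-adic field $E$.
We will enlarge $E$ finitely many times, and we assume that it contains a primitive $p$-th root of unity $\zeta$.

Write $t$ for a uniformizer and $\pi:X_0\to B_0$ for the special fiber.
As $p$ is large, this is a flat Lagrangian fibration with smooth general fiber and $R^i\pi_\ast\cO\cong\Omega^i$.
It has the same Hodge numbers as $X$, and $L$ is ample on it.
Since $\Pic^\tau$ is open in $\Pic$, the classes in $\NS(X)$ which are numerically trivial on all fibers of $X$ remain so on all fibers of $X_0$.

Put $\tO=\cO_{X_0}^{1/p}$ and $\tO_B=\cO_{B_0}^{1/p}$.
The $p$-th power map identifies these rings with $\cO_{X_0}$ and $\cO_{B_0}$.
In particular, $\tO$ has a nondegenerate Poisson bracket.

\begin{definition}
Let $U$ be \'etale over $\fX$.
A quantization of level $r\ge1$ on $U$ is a locally free $\cO_U$-algebra $\cD$ such that $\cD[1/t]$ is Azumaya, $\cD/t=\tO$, all commutators are divisible by $t^r$, and
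\[\{a,b\}:=t^{-r}[a,b]\bmod t\]
is a nonzero constant multiple of the Poisson bracket.
\end{definition}

We use two results about $p$-adic vanishing cycles.
Let $\mathcal K$ be the \'etale sheaf on $X_0$ whose stalks are the groups $\Br(\cO^{\rm sh}_{\fX,x}[1/t])[p]$.

The first is the main theorem of \cite{anp}, in the form given in \S2.2 there.
For a smooth proper scheme over $\cO_E$ whose two fibers have the same Hodge numbers and $h^{2,0}\ne0$, it provides, after a finite extension of $E$, a $p$-torsion Brauer class on the generic fiber with nonzero image in $H^0(X_0,\mathcal K)$.
Fix such a class $\beta$ on $\fX_E$.

The second is due to Bloch and Kato \cite[Theorem 1.4, Corollary 1.4.1]{blochkato}.
The sheaf $\mathcal K$ is generated by the symbols $(x,y)$.
It has a finite filtration $\mathcal K=\mathcal K^0\supset\mathcal K^1\supset\cdots$, where $\mathcal K^n$ is generated by the symbols $(1+t^nb,y)$ and vanishes when $t^n$ is divisible by $(\zeta-1)^p$.
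The nonzero graded pieces are
\[\Omega^2_{\log}\oplus\Omega^1_{\log}\quad(n=0),\qquad\Omega^1\quad(p\nmid n),\qquad d\Omega^1\oplus d\cO\quad(p\mid n,\ n>0).\]
For $n>0$ and $y$ a unit, the class of $(1+t^nb,y)$ depends only on the form $b\dlog y$, and additively so.
When $p\mid n$, this class is $db\wedge\dlog y$.
For units $x,y$, the class of $(x,y)$ in degree zero is $\dlog x\wedge\dlog y$.

\begin{proposition}\label{localmodel}
After enlarging $E$, there is an $r\ge1$ such that, \'etale locally along $X_0$, the class $\beta$ is represented by a quantization of level $r$.
\end{proposition}
\begin{proof}
Let $m$ be maximal with $\beta\in H^0(\mathcal K^m)$.
Since $X_0$ has no global $1$-forms, $m$ is divisible by $p$, possibly zero, and the leading term of $\beta$ is a $2$-form $\omega'$.
It is a nonzero multiple of $\omega$.
It is logarithmic if $m=0$, and locally exact otherwise.

Work in the strict henselization at a closed point.
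Given units $a_i,y_i$ for $1\le i\le g$, put
\[x_i=a_i,\ \ \alpha_i=\dlog a_i\quad\text{if }m=0,\qquad x_i=1+t^ma_i,\ \ \alpha_i=da_i\quad\text{if }m>0.\]

\emph{Step 1: we can arrange $\omega'=\sum\alpha_i\wedge\dlog y_i$ on $X_0$.}
This is a polynomial system over the subring of $p$-th powers.
By Artin approximation, it suffices to solve it in formal coordinates $z_j$.
Start with a solution at the closed point, and suppose that the error $\delta$ vanishes to order $n\ge1$.
If $m>0$, then $\delta$ is exact.
If $m=0$, then $\delta=\sum c_{jk}\,dz_j\wedge dz_k$ is fixed by the Cartier operator.
It is thus exact up to $\sum c_{jk}^p(z_jz_k)^{p-1}dz_j\wedge dz_k$, which has order greater than $n$.
In both cases the leading term of $\delta$ is that of $d\sum(b_i\dlog y_i-b_i'\alpha_i)$, for some $b_i,b_i'$ of order $n+1$.
Replace $y_i$ by $y_i(1+b_i')$.
Replace $a_i$ by $a_i(1+b_i)$ if $m=0$, and by $a_i+b_i$ otherwise.
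The error now has order at least $n+1$, and we iterate.

\emph{Step 2: we can arrange $\beta=\sum(x_i,y_i)+(u,t)$ with $u$ a unit.}
By Step 1 this holds modulo $\mathcal K^{m+1}$.
Suppose it holds modulo $\mathcal K^n$ with $n>m$.
Multiply $x_i$ by $1+t^nb_i$ and $y_i$ by $1+t^{n-m}b_i'$.
We claim that this changes $\sum(x_i,y_i)$ by the element of $\mathcal K^n/\mathcal K^{n+1}$ attached to the form $\sum(b_i\dlog y_i-b_i'\alpha_i)$.
This is clear for $m=0$.
For $m>0$, put $v=t^ma_i$ and $v'=t^{n-m}b_i'$.
The Steinberg relation gives, modulo $\mathcal K^{n+1}$,
\[(1+v,1+v')=(1+v+vv',1+v')=-(1+v+vv',-v)=-(1+t^na_ib_i',a_i),\]
and the claim follows.
The forms $\alpha_i,\dlog y_i$ are a basis of $\Omega^1$, and symbols $(1+t^nb,t)$ can be absorbed in $u$.
So the error can be pushed into $\mathcal K^{n+1}$.

\emph{Step 3: the order.}
Adjoining $t^{1/p}$ to $E$ kills $(u,t)$ on all charts at once.
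The algebra $\bigotimes(x_i,y_i)$ has generators with $\mathsf x_i^p=x_i$, $\mathsf y_i^p=y_i$, and $\mathsf y_i\mathsf x_i=\zeta\,\mathsf x_i\mathsf y_i$.
Put $\mathsf a_i=\mathsf x_i$ if $m=0$, and $\mathsf a_i=(\mathsf x_i-1)/t^{m/p}$ otherwise.
Then
\[[\mathsf y_i,\mathsf a_i]=h\,\mathsf x_i\mathsf y_i,\qquad h=(\zeta-1)/t^{m/p},\]
and $h$ has positive valuation because $\mathcal K^m\neq0$.
For the same reason, $\mathsf a_i$ satisfies a monic equation which reduces to $\mathsf a_i^p=a_i$.
The $a_i,y_i$ form a $p$-basis on $X_0$.
So the order generated by the $\mathsf a_i,\mathsf y_i$ is free with special fiber $\tO$, and its bracket is a multiple of the inverse of $\omega'$.
Its level is the valuation of $h$ in the enlarged field.
\end{proof}

In a quantization of level $r$ we have, for every $m\ge1$,
\begin{equation}\label{conjugation}
(1+t^m\gamma)\,a\,(1+t^m\gamma)^{-1}=a+t^{m+r}\{\gamma,a\}\mod t^{m+r+1}.
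\end{equation}
At a generic point of $t=0$, the ring $\cD/t$ is a field.
So $\cD$ is there the valuation ring of a division algebra which stays division after completion, and it is the unique maximal order.

\begin{lemma}\label{local}
Let $\cD$ be a quantization on $U$.
Let $\Lambda$ be a reflexive order on $U$, maximal in codimension one and generically isomorphic to $\cD$.
Let $x$ be a point of the special fiber $U_0$, and measure codimension in $U_0$.
\begin{enumerate}
\item Near $x$ there is a reflexive $(\Lambda,\cD)$-bimodule $\cI$ of rank $p^{2g}$, unique up to isomorphism, and $\Lambda=\End_{\cD}(\cI)$.
We have $\Lambda/t\subset\tO$, with equality in codimension at most one.
\item If equality holds at all codimension two points specializing to $x$, then $\cI$ is free over $\cD$ near $x$. In particular $\Lambda\cong\cD$ there.
\item Suppose that $x$ has codimension two, and let $W$ be the punctured spectrum of $U_0$ at $x$.
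If $\Gamma(W,\Lambda/t^j)\to\tO_x$ is onto for all $j$, then equality holds at $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take the reflexive hull of $\Lambda\cdot\cD$.
It is unique because $U$ is locally factorial and the two-sided ideals of $\cD$ are generated by central elements in codimension one.
The $\tO$-module $\cI/t$ is torsion-free of rank one.
So it is invertible in codimension one, its endomorphism ring is $\tO$, and $\Lambda/t$ embeds in the latter.

For the rest we may complete the local ring $R$ of $U$ at $x$.
When $\dim R\ge3$, Grothendieck's finiteness theorem shows that $H^2_{\mathfrak m}$ of a reflexive module has finite length.

(2) First let $x$ have codimension two, so that $W$ is a union of two affines.
Along $W$ the module $\cI$ is invertible, and it is trivial modulo $t$ because $\tO$ is regular.
Suppose that $\cI\otimes\cN$ is trivialized modulo $t^m$, for a line bundle $\cN$ on the formal neighborhood of $W$.
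Its transition function is $1+t^m\gamma$, and the obstruction at the next order is the class $\gamma\in H^1(W,\tO)$.
By \eqref{conjugation}, the obstruction to lifting $a\in\tO_x$ to $\Gamma(W,\Lambda/t^{m+r+1})$ is $\{\gamma,a\}$.
By hypothesis this vanishes for all $a$, so $d\gamma=0$ by nondegeneracy.
The kernel of $d$ on $\tO$ is $\cO$, and its image and cokernel are free $\cO$-modules.
Hence $\gamma\in H^1(W,\cO)$, and we can remove $\gamma$ by changing $\cN$.

In the limit, $\cI\otimes\cN\cong\cD$ along $W$.
The resulting isomorphisms $\Lambda/t^j\cong\cD/t^j$ extend over $x$, since both sides are free.
They give an isomorphism $\Lambda\cong\cD$.
The elements of $\cI$ which commute with $\cD$ under this identification form a reflexive $R$-module $C$ of rank one, so $C\cong R$.
Along $W$, the completion of $C$ is $\cN^{-1}$ and $C\otimes\cD\to\cI$ is an isomorphism.
Every divisor of $\operatorname{Spec}R$ meets $W$, so this map of reflexive modules is an isomorphism.

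Now let $x$ have codimension at least three.
By induction, $\cI/t$ is invertible, hence trivial, on the punctured spectrum.
Thus $H^2_{\mathfrak m}(\cI/t)=0$, and Nakayama's lemma gives $H^2_{\mathfrak m}(\cI)=0$.
Then $\cI/t$ has depth at least two, so it is isomorphic to $\tO$.

(3) The quotient of $\Gamma(W,\Lambda/t^j)$ by $\Lambda/t^j$ is the $t^j$-torsion of $H^2_{\mathfrak m}(\Lambda)$.
On these groups, reduction modulo $t$ is multiplication by $t^{j-1}$, which vanishes for large $j$.
\end{proof}

\section{Local freeness and vanishing}\label{s:free}
\begin{theorem}\label{free}
The following hold for all sufficiently large $p$.
\begin{enumerate}
\item Every $p$-bundle extends to a vector bundle on $X$.
\item Let $V_1,V_2$ be $p$-bundles such that $\nu(V_1)\neq\nu(V_2)$ modulo $p$ and $\lambda(V_1)+\lambda(V_2)\equiv-aL$ with $a>0$.
Then $\bR\pi_\ast(V_1\otimes V_2)$ is a vector bundle on $B$ placed in degree $g$.
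\end{enumerate}
\end{theorem}

Let $\beta$ be as in Proposition \ref{localmodel}.
We enlarge $E$ so that the finitely many twisted sheaves $V_\beta$ used below are defined over it.
The algebra $\End(V_\beta)$ has degree $p^g$ and class $\beta$, like the local quantizations.
So it has a unique maximal order at the generic point of $X_0$, and this order remains maximal on the \'etale charts.
We obtain a reflexive order $\Lambda=\Lambda(V)$ on $\fX$ to which Lemma \ref{local} applies.

Let $Z(V)\subset X_0$ be the support of $\tO/(\Lambda/t)$.
By Lemma \ref{local}, it has pure codimension two, and $\Lambda$ is a quantization away from it.
We want to show that it is empty.

\begin{lemma}\label{vertical}
Every component of $Z(V)$ has image of codimension two in $B_0$.
\end{lemma}
\begin{proof}
Frobenius pushforward multiplies cycles of dimension $i$ by $p^i$.
So Riemann-Roch gives $c_1(\tO)=0$ and $\ch_2(\tO)=(p^{2g-2}-p^{2g})\,c_2(X_0)/12$ numerically.
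By Lemma \ref{twist} and flatness over $\cO_E$, the classes $\ch_2(\Lambda/t)$ and $\ch_2(\tO)$ have the same product with $L^{g-1}f^{g-1}$.
Their difference is an effective cycle with support $Z(V)$.
A component with image of dimension at least $g-1$ would contribute positively.
\end{proof}

Given a second $p$-bundle $V'$, extend $\Hom(V_\beta,V'_\beta)$ to a reflexive $(\Lambda(V'),\Lambda(V))$-bimodule $\cH$ on $\fX$.
By Lemma \ref{local}(2), it is invertible away from $Z(V)\cup Z(V')$.
There $\cH/t$ is an invertible $\tO$-module, that is, the Frobenius direct image of a line bundle $\cM$ on $X_0$.
Comparing first Chern classes, we find that numerically
\begin{equation}\label{classM}
c_1(\cM)=p\,(\lambda(V')-\lambda(V)+w).
\end{equation}
The class $w$ is numerically trivial on all fibers, because the twist is locally trivial over $B$.

Consider the following condition over the complement of $\pi(Z(V))$:
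\[(\ast_j)\qquad\text{the map of sheaves }\pi_\ast(\Lambda/t^j)\to\pi_\ast\tO=\tO_B\text{ is onto.}\]
It holds for $j=1$.
We say that $V$ is \emph{obstructed} if $(\ast_{r+1})$ fails.

\begin{lemma}\label{obstructed}
If neither $V$ nor $V'$ is obstructed, then $\nu(V)=\nu(V')$ modulo $p$.
\end{lemma}
\begin{proof}
Work over the generic point of $B_0$.
The bimodule $\cH$ identifies the commutative algebras $\Lambda(V)/t^r$ and $\Lambda(V')/t^r$.
Given $u\in\tO_B$, the conditions $(\ast_{r+1})$ let us choose lifts $\hat u$ to $\Lambda(V)/t^{r+1}$ and $\hat u'$ to $\Lambda(V')/t^{r+1}$ which correspond modulo $t^r$.
Then $e\mapsto t^{-r}(\hat u'e-e\hat u)$ is a differential operator on $\cM$ with symbol $\{u,\cdot\}$.
These vector fields span the tangent bundle of the generic fiber, so $\cM$ has a connection along that fiber.
Its Hodge class there vanishes, and hence $p$ divides $\cM^gf^g$.
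By \eqref{fujiki} and \eqref{classM}, this number is $C_0(\nu(V')-\nu(V))^g$.
\end{proof}

\begin{proposition}\label{codim2}
If $V$ is obstructed, then $Z(V)$ is empty.
\end{proposition}
\begin{proof}
Let $j\le r$ be maximal such that $(\ast_j)$ holds.
The obstruction to lifting one step further is a nonzero derivation
\[\delta:\tO_B\to R^1\pi_\ast\tO\cong\Omega^1_{\tO_B},\]
defined outside codimension two by Lemma \ref{vertical}.
The cotangent bundle of projective space is simple.
So $\delta$ is a nonzero constant multiple of $d$.

Suppose that $Z(V)$ is nonempty.
Let $S$ be the local scheme of $B_0$ at a generic point of $\pi(Z(V))$.
It has dimension two, so its punctured spectrum $S^\times$ is a union of two affines $S_1,S_2$.
Let $\iota:\pi^{-1}(S^\times)\to\pi^{-1}(S)$ be the inclusion.
We regard all modules killed by a power of $t$ as \'etale sheaves on these schemes.
The functor $R^1\iota_\ast$ is computed by the cover $S_1,S_2$, and it is exact on sheaves filtered by vector bundles.
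By flat base change,
\begin{equation}\label{basechange}
H^i(\pi^{-1}(S),R^1\iota_\ast\tO)=H^1(S^\times,\Omega^i_{\tO_B}).
\end{equation}

On each \'etale chart $U$ we have a quantization $\cD$ and a bimodule $\cI$.
The bimodule is invertible along the preimage $U^\times$ of $S^\times$.
We prove the following by induction on $m$.
\begin{quote}
There is a line bundle $\cN$ on the formal neighborhood of $S^\times$ such that, on all sufficiently small charts, $\cI\otimes\pi^\ast\cN$ has a generator $e$ modulo $t^m$ over $U^\times$.
\end{quote}
This gives $\Lambda/t^m\cong\cD/t^m$ over $U^\times$ for every $m$, and then Lemma \ref{local}(3) contradicts the choice of $S$.
The case $m=1$ holds because $\tO$ is regular.

Assume the statement for $m$, and replace $\cI$ by $\cI\otimes\pi^\ast\cN$.
By \eqref{conjugation}, the algebra $\bar\Lambda=\iota_\ast\iota^\ast(\Lambda/t^{r+1})$ is locally isomorphic to $\cD/t^{r+1}$.
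For $i\le r+1$, let $\cU_i$ be the sheaf $\bar\Lambda/t^i$ with the commutative group law $a+b+t^mab$.
Over $S^\times$ it equals $(1+t^m\Lambda)/(1+t^{m+i}\Lambda)$.
The lifts of $e$ modulo $t^{m+r+1}$ form a torsor over $U^\times$ for the left action of $\cU_{r+1}$.

Another choice of $e$ differs by right multiplication by a unit of $\cD$.
By Lemma \ref{local}(2) applied to two quantizations, a change of chart locally tensors $\cI$ on the right with a free bimodule.
Neither operation changes the torsor.
So the torsors define a global section $c$ of $R^1\iota_\ast\cU_{r+1}$.
By \eqref{basechange}, its image in $R^1\iota_\ast\cU_1$ is a class
\[\gamma\in H^1(S^\times,\tO_B).\]
This class is the obstruction to lifting $e$ modulo $t^{m+1}$.

By $(\ast_j)$, every section of $\tO_B$ over $S_1\cap S_2$ lifts to $\cU_j$.
Apply \eqref{basechange} successively to the graded pieces of $\cU_j$.
It follows that the image of $c$ in $R^1\iota_\ast\cU_j$ is represented by a section $a$ of $\cU_j$ over $\pi^{-1}(S_1\cap S_2)$, and $a\bmod t$ represents $\gamma$.
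The connecting map of
\[0\to\tO\to\cU_{j+1}\to\cU_j\to0\]
sends $a$ to $\delta(a\bmod t)$.
But the class of $a$ lifts to $R^1\iota_\ast\cU_{j+1}$, since $j\le r$.
Hence $d\gamma=0$ in $H^1(S^\times,\Omega^1_{\tO_B})$.
As in Lemma \ref{local}, this means that $\gamma\in H^1(S^\times,\cO_{B_0})$.
Twisting $\cN$ by the cocycle $1-t^m\gamma$ removes the obstruction and completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
(1) By Lemma \ref{obstructed}, one of $V$ and $V^\vee$ is obstructed, and we may assume that it is $V$.
Then $\Lambda(V)$ is locally free along $X_0$, hence on the proper scheme $\fX$.
So $\End(V_\beta)$ is locally free on $X$, and therefore so is $\End(V)$.
Over a regular local ring, a reflexive module with free endomorphism ring is free \cite[Theorem 4.4]{ag}.

(2) The sets $\{\nu(V_1),-\nu(V_2)\}$ and $\{\nu(V_2),-\nu(V_1)\}$ are disjoint modulo $p$.
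By Lemma \ref{obstructed}, after exchanging the indices we may assume that $V=V_1$ and $V'=V_2^\vee$ are both obstructed.
Then $\cH$ is locally free, and $\cH/t$ is everywhere the Frobenius direct image of $\cM$.
By \eqref{classM}, the bundle $\cM$ is relatively ample.
Kodaira vanishing holds on $X_0$ by \cite{di}, so $\bR\pi_\ast\cM$ is a vector bundle in degree zero.
By base change and properness, so is $\bR\pi_\ast\cH$.
Over $\mathbb C$, and locally on $B$, the sheaf $\cH$ is $V_1^\vee\otimes V_2^\vee$.
Now apply relative Serre duality.
\end{proof}

\section{The Poincar\'e sheaf}\label{s:poincare}
We extend a kernel $\cQ$ to $\cY\times_BX$ by direct image, and keep the same name.
The fiber product is Gorenstein, so the extension is coherent and reflexive.
For two kernels which are flat over $X$, let $\cQ_1\ast\cQ_2\in D^b(\cY\times_B\cY)$ be the direct image of their tensor product over $X$.
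We will use two elementary facts.
\begin{enumerate}
\item[(A)] A sheaf which is flat over $B$, or MCM, is the direct image of its restriction over $B^\circ$.
\item[(B)] Let $\mathcal C$ be a bounded coherent complex on a projective $S$-scheme.
Suppose that the direct image of $\mathcal C(m)$ is a vector bundle in degree $i$ for infinitely many $m>0$.
Then $\mathcal C$ is a sheaf in degree $i$, flat over $S$.
The same holds on a quotient by $K$ if we allow twists by all characters.
\end{enumerate}
The first follows from depth.
For the second, use Serre vanishing and note that the sections over the complement of a hyperplane are a filtered colimit of these vector bundles.

\begin{lemma}\label{formal}
Suppose that a kernel $\cQ$ and its dual are flat over $X$, and that $\cQ\ast\cQ^\vee$ is a sheaf in degree $g$, flat over $B$.
Then $\cQ$ is MCM, and $\Phi_{\cQ}$ is fully faithful with right adjoint given by $\cQ^\vee[g]$.
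If $\cY$ is smooth, then $\Phi_{\cQ}$ is an equivalence.
\end{lemma}
\begin{proof}
Work with quasi-coherent derived categories.
Let $\Phi=\Phi_{\cQ}$, and let $\Phi'$ be the functor in the other direction with kernel $\cQ^\vee[g]$.
By (A), we have $\Phi'\Phi\cong\id$.
On perfect complexes, the right adjoint of $\Phi$ has kernel $\bR\Hom(\cQ,\cO)[g]$.
So the natural map $\cQ^\vee\to\bR\Hom(\cQ,\cO)$ gives a transformation $\epsilon:\Phi\Phi'\to\id$.

The transformations $\epsilon\Phi$ and $\Phi'\epsilon$ are induced by endomorphisms of the reflexive sheaves $\cQ$ and $\cQ^\vee$.
These are invertible over $B^\circ$, hence everywhere.
It follows formally that $\epsilon$ is the counit of an adjunction with invertible unit.
Thus $\Phi$ is fully faithful, and the map from $\Phi'$ to the right adjoint is an isomorphism.
Testing on the powers of $L$ gives $\cQ^\vee=\bR\Hom(\cQ,\cO)$, so $\cQ$ is MCM.

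If $\cY$ is smooth, the image of $D^b(\cY)$ is admissible.
It is then all of $D^b(X)$, because $X$ is connected with trivial canonical bundle.
\end{proof}

We first treat kernels from $X$ to itself.
Call such a kernel \emph{normalized} if its transform takes $\cO$ to a shift of $\cO$ over $B^\circ$.
This property passes to duals and transposes.
We abbreviate $\theta(\cQ,L)$ to $\theta(\cQ)$.

\begin{proposition}\label{composition}
Let $\cQ_1,\cQ_2$ be normalized kernels with $\theta(\cQ_1)+\theta(\cQ_2)\equiv-aL$ and $a\ge0$.
Then both are flat over the target, and $\cQ_1\ast\cQ_2$ is a sheaf in degree $g$, flat over $B$.
\end{proposition}
\begin{proof}
Apply Proposition \ref{family} to the transpose $\cQ_i^\top$, with $N$ a shift of $\cO$.
By Dirichlet's theorem and Theorem \ref{free}(1), there are infinitely many $m_i>0$ for which the bundle $\Phi_{\cQ_i^\top}(L^{m_i})$ on $X^\circ$ extends to a vector bundle on $X$.
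Let $N_i$ be the dual of this vector bundle.
By Serre duality, $\Phi_{\cQ_i}(N_i)=L^{-m_i}$ over $B^\circ$.
Fix $m_1,m_2$ so that the two numbers $q(m_iL+\theta(\cQ_i),f)$ are different.

Now apply Proposition \ref{family} to $\cQ_i$ and $N_i$.
The constant $c_i$ is positive, because a semi-homogeneous bundle with nonzero cohomology only in degree zero has ample slope.
Take large primes $p$ with $p-1$ sufficiently divisible, and put $k_i=(p-1)/c_i$.
The reflexive sheaves
\[V_i=(\pr_2)_\ast(\cQ_i\otimes\pr_1^\ast(N_i\otimes L^{k_i}))\]
extend $p$-bundles, so they are locally free.
By (B), the sheaf $\cQ_i$ is flat over the target.

Modulo $p$ we have $\nu(V_i)=-q(m_iL+\theta(\cQ_i),f)$. Moreover,
\[\lambda(V_1)+\lambda(V_2)\equiv-\frac{(p-1)a+m_1+m_2}{p}\,L.\]
So Theorem \ref{free}(2) shows that $\bR\pi_\ast(V_1\otimes V_2)$ is a vector bundle in degree $g$.
This complex is the direct image of
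\[(\cQ_1\ast\cQ_2)\otimes(N_1\boxtimes N_2)\otimes(L^{k_1}\boxtimes L^{k_2}).\]
As $p$ varies, the last factor runs through powers of one ample line bundle, so (B) applies again.
\end{proof}

Since $\theta(\cQ)+\theta(\cQ^\vee)\equiv0$, Lemma \ref{formal} now gives an extension theorem for equivalences.

\begin{corollary}\label{hartogs}
Every normalized kernel extends to an MCM sheaf on $X\times_BX$ inducing an autoequivalence of $D^b(X)$.
\end{corollary}

We return to a dual model $\cY$, and let $M$ be very ample on its coarse space.
Over $B^\circ$, consider the autoequivalence
\[\Psi=\Phi_{\cP^\circ}\circ(M\otimes-)\circ\Phi_{\cP^\circ}^{-1}.\]

\begin{proposition}\label{convolution}
For $m\gg0$, the functor $\Psi^m[-g]$ is induced by a normalized kernel.
Its extension $\cT_m$ is MCM, and composition of kernels gives $\cT_m\circ\cT_m\cong\cT_{2m}[-g]$ over all of $B$.
\end{proposition}
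\begin{proof}
The kernel of $\Psi^m[-g]$ is the direct image of the sheaf $\cP^{\circ\vee}\otimes M^m\otimes\cP^\circ$ on $X^\circ\times_B\cY^\circ\times_BX^\circ$.
This sheaf is MCM, being flat over $\cY^\circ$ with Cohen-Macaulay fibers.
For $m\gg0$ its direct image is a sheaf.
By Grothendieck duality, the derived dual of the direct image has no cohomology in positive degrees, since the fibers have dimension $g$.
So the direct image is MCM.
It is normalized because $\Phi_{\cP^\circ}(\tau_\ast\cO)=\cO$ by \eqref{normalization}.
Hence $\cT_m$ is MCM by Corollary \ref{hartogs}.

Apply Proposition \ref{family} to $\cP^\circ$ and $N=\Phi_{\cP^\circ}^{-1}(L^j)$ for $j\gg0$.
With $\theta_M=\theta(\cP^\circ,M)$, it gives
\[\lambda(\Psi^{\pm m}(L^j))\equiv\theta_M+\frac{jL-\theta_M}{n},\qquad n^g=\rk\Psi^{\pm m}(L^j).\]
As $j\to\infty$ we have $|n|\to\infty$.
So $\theta(\cT_m)$ and $\theta((\cT_m^\top)^\vee)\equiv-\theta(\cT_m^\top)$ both lie in $\theta_M+\mathbb QL$.
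Thus $\theta(\cT_m)+\theta(\cT_m^\top)$ is a multiple of $L$.
On a smooth fiber, each summand restricts to the slope of the image of a point.
This image is the Fourier transform of an ample line bundle, so the multiple is negative.

By Proposition \ref{composition}, the complex $\cT_m\circ\cT_m=\cT_m\ast\cT_m^\top$ is a sheaf in degree $g$, flat over $B$.
It agrees with $\cT_{2m}[-g]$ over $B^\circ$, and we conclude by (A).
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{equivalence}]
Let $\cP$ be the direct image of $\cP^\circ$, and let $m\gg0$.
A section of $\pi$ lies in the smooth locus of $\pi$.
So the restrictions of $\cT_m$ to $\sigma_\rho\times_BX$ and $X\times_B\sigma_\rho$ are MCM sheaves on $X$, that is, vector bundles.
By \eqref{normalization} we have
\[\cT_m|_{\sigma_\rho\times X}=(\pr_X)_\ast(\cP\otimes M^m\otimes\rho^{-1}),\qquad\cT_m|_{X\times\sigma_{\rho'}}=(\pr_X)_\ast(\cP^\vee\otimes M^m\otimes\rho')\]
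over $B^\circ$.
These identities hold everywhere, since both sides are reflexive.
By (B), the sheaves $\cP$ and $\cP^\vee$ are flat over $X$.

It follows that the direct image to $B$ of
\[(\cP\ast\cP^\vee)\otimes\bigl((M^m\otimes\rho^{-1})\boxtimes(M^m\otimes\rho')\bigr)\]
is the derived pullback of $\cT_m\circ\cT_m\cong\cT_{2m}[-g]$ along $(\sigma_\rho,\sigma_{\rho'}):B\to X\times_BX$.
This section lies in the smooth locus, where $\cT_{2m}$ is locally free.
So the direct image is a vector bundle in degree $g$.
By (B), the hypotheses of Lemma \ref{formal} are satisfied.

It remains to note that the right adjoint is also a left adjoint.
This follows from Serre duality, because $X$ and $Y$ have the same dimension and trivial dualizing sheaves.
\end{proof}

\section{Theorem of the square and Tate-Shafarevich twists}\label{s:square}
By \cite{kimneron,sacca}, there is a smooth commutative group scheme $G\to B$ with connected fibers which acts on $X$ and extends the translation action of $A$.
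The orbit map of $\sigma$ identifies $G$ with an open subset of $X$.

\begin{proof}[Proof of Theorem \ref{square}]
First work over $B^\circ$.
The space $G^\circ\times_B\cY^\circ$ is smooth, so $\cP$ is invertible on it.
Up to the fixed twist used for \eqref{normalization}, both sides of the identity are families of stable sheaves as in Proposition \ref{codim1}.
If $\cY=Y$, they are parametrized by $G\times_BY$.
If $\cY=[X/K]$, they are parametrized by $G\times_BX$.
In the second case the right-hand side is stable because $G$ has connected fibers, so that the line bundles it parametrizes are deformations of $\cO$.
The two classifying maps agree over the generic point of $B$, so they are equal.
The two families also have isomorphic restrictions along the section used to rigidify them.
Hence they are isomorphic.

Let $G'\subset G$ be the largest open set such that $\cP$ is invertible on $G'\times_B\cY$.
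It contains $\sigma$, because $\cP|_{\sigma\times\cY}$ is MCM and is trivial over $B^\circ$.
On $G'\times_BX\times_B\cY$ both sides are MCM, as $\mu$ is smooth.
So the identity holds there by (A).
This shows that $G'$ is closed under addition.
It is dense in every fiber of $G$, and therefore $G'=G$.
\end{proof}

We finish with fibrations that need not have a section, arguing as in \cite[\S6]{bai}.
An \'etale cocycle $\Sigma=(\Sigma_{ij})$ with values in $G$ reglues $X$ to an algebraic space $X^\Sigma\to B$.

\begin{corollary}
There is a class $\alpha\in H^2(\cY,\mathbb G_m)$ such that $\cP$ glues to a twisted MCM sheaf on $X^\Sigma\times_B\cY$.
This sheaf induces a fully faithful functor $\Perf(\cY,\alpha)\to D^b(X^\Sigma)$, which is an equivalence when $\cY$ is smooth.
\end{corollary}
\begin{proof}
Let $P_{ij}$ be the restriction of $\cP$ to $\Sigma_{ij}\times\cY$.
By Theorem \ref{square}, these line bundles are the gluing data of a gerbe on $\cY$, and translation by $\Sigma_{ij}$ takes $\cP$ to $\cP\otimes P_{ij}$.
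The isomorphisms are compatible once they are rigidified along the zero sections.
This gives the twisted sheaf.
Whether the unit and counit of the adjunction are isomorphisms can be checked on kernels, \'etale locally on $B$.
There it follows from Theorems \ref{main} and \ref{equivalence}.
\end{proof}

\end{document}
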